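\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\bG{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\bT{\mathbf{T}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cM{\mathcal{M}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{Failure of Measure Rigidity in $p$-adic and Exceptional Groups}
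\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a split simple group of rank at least two over $\R$ or over a finite extension of $\Q_p$. A conjecture of Katok, Spatzier and Margulis predicts that an ergodic measure for the diagonal group on a lattice quotient of $G$ is homogeneous, unless it has a rank one factor. Here the conjecture is disproved, over each of these fields, for \textit{every} lattice in the groups of type $B_m$ ($m\ge2$), $G_2$ and $E_8$, and for a family of cocompact lattices in the groups of type $D_{2m}$ ($m\ge 2$) and $E_7$. Each of these quotients carries continuum many ergodic measures that have full support and are singular to the Haar measure.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A theorem of Furstenberg \cite{F} states that a closed subset of $\R/\Z$ which is invariant under multiplication by $2$ and by $3$ is either finite or the whole circle. Each of the two maps alone has a wealth of invariant sets and measures, so rigidity comes from their joint action. A similar contrast is expected between the geodesic flow on a hyperbolic surface and the action of a diagonal group of rank at least two. For measures of positive entropy on the space of lattices, it was confirmed by Einsiedler, Katok and Lindenstrauss.

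\begin{theorem}[{\cite[Theorem 1.3]{EKL}}]\label{thm:EKL}
Let $n\ge3$, and let $\mu$ be a probability measure on $\SL_n(\Z)\backslash\SL_n(\R)$ that is invariant and ergodic under the group of positive diagonal matrices. If some element of this group acts with positive entropy, then $\mu$ is the invariant measure on a closed orbit of a closed subgroup.
\end{theorem}

Rigidity theorems for other real and $p$-adic semisimple groups were obtained in \cite{KS,EK,EL15}. All of them assume positive entropy. The present paper concerns the conjecture that no such assumption is needed, and its statement requires some notation.

\subsection{Diagonal Actions over a Local Field}\hfill\\
Throughout, $k$ is $\R$ or a finite extension of $\Q_p$, with absolute value $|\cdot|$. Let $\bG_0$ be a simply connected Chevalley group with an irreducible root system of rank $r\ge2$, and let $\bT_0$ be its standard maximal torus. Define
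\[G=\bG_0(k)\qquad\text{and}\qquad A=\bT_0(k).\]
The group $A$ is called the \textbf{diagonal group}. Given a lattice $\Gamma\subseteq G$, the group $G$ acts from the right on $X=\Gamma\backslash G$ and preserves the Haar probability measure $m_X$. A probability measure on $X$ is \textbf{homogeneous} if it is $L$-invariant and supported on a closed orbit $xL$, for some closed subgroup $L\subseteq G$. The word \textbf{ergodic} always refers to an $A$-invariant, $A$-ergodic probability measure.

An example of Rees (see \cite[\S5]{LW} and \cite{EK}) shows that an ergodic measure need not be homogeneous. In it, $A$ lies in a closed subgroup $L$ with a closed orbit $xL$. This orbit fibres over a homogeneous space of a quotient group of $L$, and the image of $A$ in that quotient has rank one. Every invariant measure of the rank one action then lifts to $X$. A measure carried by an orbit $xL$ with such a fibration is said to have a \textbf{rank one factor}. It is conjectured that there is no other obstruction. The real case is due to Katok and Spatzier \cite{KS} and to Margulis \cite{M00}. The $p$-adic actions were studied by Mozes \cite{Moz}, and a formulation that includes them is given in \cite{EL06}.

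\begin{conjecture}[{\cite{KS,M00,EL06}}]\label{conj:KSM}
Every ergodic measure on $X$ is homogeneous or has a rank one factor.
\end{conjecture}

\begin{remark}\label{rem:full}
Conjecture \ref{conj:KSM} implies that \textit{$m_X$ is the only ergodic measure of full support}. Indeed, suppose that $xL=X$ for a closed subgroup $L\supseteq A$. As $\Gamma$ is countable, $L$ is open by Baire's theorem. Conjugation by $A$ shows that $L$ contains every root group, and so $L=G$. Finally, $G$ is simple modulo its finite centre, so it has no quotient in which $A$ has rank one.
\end{remark}

\subsection{Orbit Closures and Limits of Compact Orbits}\hfill\\
This subsection describes the closest earlier work, none of which is used in the proofs.

Margulis \cite{M00} also made a topological version of Conjecture \ref{conj:KSM}. Counterexamples to it were found by Maucourant \cite{Mau} for proper subgroups of $A$, and by Shapira \cite{Sha} and Tomanov \cite{Tom} for unbounded orbits of $A$ itself. In positive characteristic, Huang and Shi \cite{HS} constructed a bounded orbit that is not closed. In December 2026, Wang and Wei obtained bounded examples over the real numbers.

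\begin{theorem}[{\cite[Theorem A]{WW}}]\label{thm:WW}
Let $m\ge2$, and let $T$ be a maximal connected diagonal subgroup of $\Sp_{2m}(\R)$. There is a point $x\in\Sp_{2m}(\R)/\Sp_{2m}(\Z)$ such that $Tx$ is bounded and $\overline{Tx}\setminus Tx$ cannot be covered by countably many orbits of proper closed subgroups.
\end{theorem}

These are statements about orbit closures rather than invariant measures. On the side of measures, Solan and Yifrach \cite{SY} showed that, on the space of lattices, every ergodic measure occurs as a component of a limit of measures on compact orbits. The measures constructed below are limits of this kind, and they are themselves ergodic.

\subsection{Main Results}\hfill\\
The results are divided according to the lattices to which they apply. They share the following conclusion.

\begin{definition}
An ergodic measure on $X$ is called \textbf{exotic} if it has full support and is singular with respect to $m_X$.
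\end{definition}

By Remark \ref{rem:full}, every exotic measure is a counterexample to Conjecture \ref{conj:KSM}. By ergodicity, it gives no mass to any proper closed $A$-invariant subset of $X$.

\subsubsection{\textbf{Disproving Conjecture \ref{conj:KSM} for Every Lattice}}\hfill\\
The first theorem places no condition on the field $k$ or on the lattice.

\begin{theorem}\label{thm:every}
Let $\bG_0$ be of type $B_m$ with $m\ge2$, or of type $G_2$ or $E_8$. For every lattice $\Gamma\subseteq G$, the space $\Gamma\backslash G$ carries continuum many exotic measures. They can be chosen to be weak star limits of invariant measures on compact $A$-orbits.
\end{theorem}

\begin{example}
Let $p$ be an odd prime and let $n\ge5$ be odd. The sum of $n$ squares is split over $\Q_p$, so Theorem \ref{thm:every} applies to the compact space $\Spin_n(\Z[1/p])\backslash\Spin_n(\Q_p)$. It also applies to $G_2(\Z)\backslash G_2(\R)$, to $E_8(\Z)\backslash E_8(\R)$, and to all compact quotients of these two real groups by lattices.
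\end{example}

In type $F_4$, the same phenomenon occurs inside a closed orbit.

\begin{corollary}\label{cor:F4}
Let $\bG_0$ be of type $F_4$, and let $L\supseteq A$ be a split subgroup $\Spin_9(k)$ of $G$. For every lattice $\Gamma\subseteq G$, there is a closed orbit $xL\subseteq X$ of finite volume that carries continuum many ergodic measures which have support $xL$ and are singular to the $L$-invariant measure.
\end{corollary}

\subsubsection{\textbf{Types $D_{2m}$ and $E_7$}}\hfill\\
In these types, the argument applies to the arithmetic lattices $\Gamma_E$ that come from twisting $\bG_0$ by its Chevalley involution. Their definition is given in Section \ref{sec:reciprocal}.

\begin{theorem}\label{thm:some}
Let $\bG_0$ be of type $D_{2m}$ with $m\ge2$, or of type $E_7$. The conclusion of Theorem \ref{thm:every} holds for every lattice that is commensurable with some $\Gamma_E$. For every $k$, this family contains cocompact lattices.
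\end{theorem}

\begin{remark}
Types $A_m$, $C_m$ ($m\ge3$), $D_{2m+1}$ and $E_6$ are not treated. In particular, nothing is claimed about $\SL_n(\Z)\backslash\SL_n(\R)$ or about Littlewood's conjecture.
\end{remark}

\subsubsection{\textbf{Structure of Paper}}\hfill\\
The proofs apply the mechanism behind Rees's example infinitely many times, in changing directions. A compact $A$-orbit is replaced by a second one that follows it for most of the time, but makes an excursion along a root subgroup. The point is to keep enough root subgroups rational for the new orbit, so that the step can be repeated.

Section \ref{sec:baire} shows that a family of compact orbits which permits this repetition yields exotic measures. The category argument used there goes back to Parthasarathy \cite{Par} and Sigmund \cite{Sig}; an explicit construction of ergodic limits of periodic measures appears in \cite{GIKN}. Section \ref{sec:perturb} carries out a single step, and Section \ref{sec:arith} recalls what is needed about arithmetic lattices. The families are constructed in Section \ref{sec:orth} for type $B_m$, and in Section \ref{sec:reciprocal} for the other types. In the latter case, $r$ commuting root subgroups are perturbed at once by the same symmetric matrix. Such matrices are reciprocal elements, in the terminology of Sarnak \cite{Sar}. Section \ref{sec:proofs} deduces the main results.

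\section{From Compact Orbits to Exotic Measures}\label{sec:baire}
For $t\in k^\times$, define
\[d(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad D=\{d(t):t\in k^\times\},\qquad j=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\]
The following facts about Chevalley groups are standard \cite{St}. For each root $\alpha$, there is a closed embedding $\varphi_\alpha:\SL_2\to\bG_0$ over $\Q$ which maps the upper and lower unipotent subgroups to the root groups of $\alpha$ and $-\alpha$, and which satisfies $\varphi_\alpha(d(t))=\alpha^\vee(t)$. Any such map is called a \textbf{root embedding}. The group $G_\alpha=\varphi_\alpha(\SL_2(k))$ is normalized by $A$, and it commutes with $\beta^\vee(t)$ whenever $\beta$ is orthogonal to $\alpha$. The groups $G_\alpha$ generate $G$.

The stabilizer of a point $x=\Gamma g$ is denoted by $\Lambda_x=g^{-1}\Gamma g$. If $xA$ is compact, then $\mu_x$ denotes the $A$-invariant probability measure on it.

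\begin{definition}\label{def:flexible}
Let $\cP\subseteq X$ be a nonempty set of points with compact $A$-orbits. Then $\cP$ is \textbf{flexible} if there is a set of roots $\Psi$ with the following properties.
\begin{enumerate}
\item The groups $G_\alpha$ with $\alpha\in\Psi$ generate $G$.
\item Let $x\in\cP$, let $\alpha\in\Psi$, and let $W\subseteq X$ be an open set that meets $xG_\alpha$. Then there are points $x_n\in\cP$ such that $\mu_{x_n}\to\mu_x$ in the weak star topology, and $x_nA\cap W\ne\emptyset$ for all $n$.
\end{enumerate}
\end{definition}

The restriction on $W$ is removed by iteration.

\begin{lemma}\label{lem:iterate}
Let $\cP$ be flexible, let $x\in\cP$, and let $\mathcal U$ be an open set of measures containing $\mu_x$. For every nonempty open set $W\subseteq X$, there is $x'\in\cP$ with $\mu_{x'}\in\mathcal U$ and $\mu_{x'}(W)>0$.
\end{lemma}

\begin{proof}
There are $a\in A$ and $g_1,\dots,g_\ell\in\bigcup_{\alpha\in\Psi}G_\alpha$ with $xag_1\cdots g_\ell\in W$. The proof is by induction on $\ell$, for all $x\in\cP$ with $\mu_x\in\mathcal U$ at once. If $\ell=0$, take $x'=x$.

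Let $\ell\ge1$, let $g_1\in G_\alpha$ with $\alpha\in\Psi$, and put $g=g_2\cdots g_\ell$. The open set $Wg^{-1}a^{-1}$ contains the point $xag_1a^{-1}$ of $xG_\alpha$. By flexibility, there is $y\in\cP$ such that $\mu_y\in\mathcal U$ and $yA$ meets $Wg^{-1}a^{-1}$. Hence $ya'g_2\cdots g_\ell\in W$ for some $a'\in A$, and the induction hypothesis applies to $y$.
\end{proof}

\begin{theorem}\label{thm:baire}
If $\cP$ is flexible, then the weak star closure of $\{\mu_x:x\in\cP\}$ contains continuum many exotic measures.
\end{theorem}

\begin{proof}
Let $\widehat X$ be the one point compactification of $X$, or $X$ itself if it is compact. The $A$-invariant probability measures on $\widehat X$ form a compact, metrizable, convex set. Let $\cM$ be the closure of $\{\mu_x:x\in\cP\}$ in this set. Each of the following is a dense $G_\delta$ subset of $\cM$.
\begin{enumerate}
\item The set of ergodic measures in $\cM$. Indeed, the ergodic measures are the extreme points of the convex set above, and these form a $G_\delta$ set \cite[Proposition 1.3]{Ph}. Every $\mu_x$ is ergodic.
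\item The set of $\mu\in\cM$ with $\mu(X)=1$. Indeed, it is the intersection of the open sets $\{\mu(X)>1-1/n\}$, and it contains every $\mu_x$.
\item The set of $\mu\in\cM$ with $\mu(W)>0$ for every nonempty $W$ in a countable base of $X$. Indeed, each of these conditions is open, and is dense by Lemma \ref{lem:iterate}.
\end{enumerate}
By Baire's theorem, the intersection $\mathcal E$ of the three sets is a dense $G_\delta$ subset of $\cM$. It consists of ergodic measures on $X$ of full support.

An isolated point of $\cM$ would lie in $\mathcal E$ and would also be one of the measures $\mu_x$. This is impossible, since $xA\neq X$. Thus $\cM$ is a nonempty perfect compact metric space, and $\mathcal E$ has the cardinality of the continuum. Finally, $m_X$ is ergodic by the Howe--Moore theorem, and distinct ergodic measures are mutually singular. Therefore, every member of $\mathcal E\setminus\{m_X\}$ is exotic.
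\end{proof}

\begin{remark}
For $k=\R$, Conjecture \ref{conj:KSM} is often stated for the identity component $A^\circ$. An exotic measure has finitely many $A^\circ$-ergodic components, which are translates of one another. The support of one of them has nonempty interior, and therefore equals $X$, because $m_X$ is $A^\circ$-ergodic. Hence the components contradict that version as well.
\end{remark}

\section{Perturbing a Compact Orbit}\label{sec:perturb}
\subsection{Closed Orbits in Rank One}\hfill\\
The next lemma is the classical closing of a homoclinic orbit, written in matrices so that symmetry can be tracked. It uses the standard fact that a lattice in $\SL_2(k)$ acts minimally on $\mathbb P^1(k)$: its limit set is the whole boundary of the hyperbolic plane or of the Bruhat--Tits tree. Below, $\SO_2$ is the algebraic group of matrices $c\in\SL_2$ with $c^{\top}c=1$. It is a one dimensional torus containing $j$.

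\begin{lemma}\label{lem:rankone}
Let $\Delta\subseteq\SL_2(k)$ be a lattice containing $u=d(\lambda)$, where $|\lambda|>1$. Let $O\subseteq\SL_2(k)$ be a nonempty open set. There are $\gamma_n\in\Delta$, $c_n\in\SL_2(k)$ and $\lambda_n\in k^\times$ such that
\begin{enumerate}
\item $\gamma_n=c_nd(\lambda_n)c_n^{-1}$, where $|\lambda_n|>1$ and $|\lambda_n|\to\infty$;
\item the entries of $c_n-1$ are bounded by a constant multiple of $|\lambda_n|^{-1}$;
\item $\Delta c_nD\cap O\neq\emptyset$.
\end{enumerate}
If $\Delta$ is stable under transposition, one can take $\gamma_n$ symmetric and $c_n\in\SO_2(k)$.
\end{lemma}

\begin{proof}
Let $e_1,e_2$ be the standard basis of $k^2$, and write $\nu(z)=\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$. The group $\nu(k)D$ is the stabilizer of the line $ke_2$. By minimality, $\Delta\nu(k)D$ is dense in $\SL_2(k)$. Hence the open set
\[\Omega=\{z\in k:\Delta\nu(z)D\cap O\ne\emptyset\}\]
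is nonempty. By minimality again, there is $h\in\Delta$ with $h_{11}\ne0$ and $h_{21}/h_{11}\in\Omega$.

In general, put $s=h$. If $\Delta$ is stable under transposition, put $s=hu^Mh^{\top}$ instead, where $M$ is large. This matrix is symmetric and lies in $\Delta$. Since $h_{11}\neq0$, the line spanned by $se_1$ tends to the line spanned by $he_1$ as $M\to\infty$. In both cases, one therefore has
\[s\in\Delta,\qquad s_{11}\ne0,\qquad s_{21}/s_{11}\in\Omega.\]
Define
\[\gamma_n=u^nsu^n=\begin{pmatrix}\lambda^{2n}s_{11}&s_{12}\\s_{21}&\lambda^{-2n}s_{22}\end{pmatrix}.\]
The trace of $\gamma_n$ tends to infinity. So, for large $n$, the eigenvalues $\lambda_n^{\pm1}$ of $\gamma_n$ lie in $k$, and they can be labelled so that $\lambda^{-2n}\lambda_n\to s_{11}$. Eigenvectors for $\lambda_n$ and $\lambda_n^{-1}$ are $(1,\xi_n)^\top$ and $(\eta_n,1)^\top$ respectively, where
\[\xi_n=\frac{s_{21}}{\lambda_n-\lambda^{-2n}s_{22}},\qquad \eta_n=\frac{-s_{12}}{\lambda_n-\lambda^{-2n}s_{22}}.\]
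Using the analytic square root near $1$, put
\[c_n=(1-\xi_n\eta_n)^{-1/2}\begin{pmatrix}1&\eta_n\\\xi_n&1\end{pmatrix}.\]
Then (1) and (2) hold for large $n$. If $s$ is symmetric, then so is $\gamma_n$, and $\eta_n=-\xi_n$, which gives $c_n\in\SO_2(k)$. Finally,
\[u^{-n}c_nu^n=(1-\xi_n\eta_n)^{-1/2}\begin{pmatrix}1&\lambda^{-2n}\eta_n\\\lambda^{2n}\xi_n&1\end{pmatrix}\longrightarrow\nu(s_{21}/s_{11}).\]
The left hand side lies in $\Delta c_nD$, and the limit lies in the open set $\Delta OD$. Thus (3) holds for large $n$. Discarding finitely many terms completes the proof.
\end{proof}

\subsection{Passing to Higher Rank}\hfill\\
Property (2) says that $c_n$ is close enough to the identity for the new orbit to follow the old one during almost all of its period. This remains true when the perturbation is made in several commuting root subgroups at the same time.

\begin{lemma}\label{lem:perturb}
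Let $\alpha_1,\dots,\alpha_r$ be pairwise orthogonal roots, and let $1\le l\le r$. Let $\varphi_1,\dots,\varphi_l$ be root embeddings for $\alpha_1,\dots,\alpha_l$ whose images commute. Let $\Delta$ be as in Lemma \ref{lem:rankone}, and suppose that $x\in X$ satisfies the following conditions:
\begin{enumerate}
\item[(a)] $\varphi_i(\Delta)\subseteq\Lambda_x$ for every $i\le l$;
\item[(b)] for every $i>l$, there is $\rho_i\in k^\times$ with $|\rho_i|>1$ and $\alpha_i^\vee(\rho_i)\in\Lambda_x$.
\end{enumerate}
Then $xA$ is compact. Moreover, for every open set $W\subseteq X$ meeting $xG_{\alpha_1}$, the set $O$ in Lemma \ref{lem:rankone} can be chosen so that the points
\[x_n=x\varphi_1(c_n)\cdots\varphi_l(c_n)\]
have compact $A$-orbits, $\mu_{x_n}\to\mu_x$, and $x_nA\cap W\ne\emptyset$ for all large $n$.
\end{lemma}

\begin{proof}
Choose a nonempty open set $O$ and a neighbourhood $N$ of the identity in $\SL_2(k)$ such that $x\varphi_1(O)\varphi_2(N)\cdots\varphi_l(N)\subseteq W$. Apply Lemma \ref{lem:rankone}. For each $n$, there are $\delta\in\Delta$ and $z\in k^\times$ with $\delta c_nd(z)\in O$. By (a),
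\[x_n\alpha_1^\vee(z)=x\varphi_1(\delta c_nd(z))\varphi_2(c_n)\cdots\varphi_l(c_n).\]
This point lies in $W$ once $c_n\in N$.

For $\mathbf t=(t_1,\dots,t_r)\in(k^\times)^r$, write $a(\mathbf t)=\prod_i\alpha_i^\vee(t_i)$. The coroots $\alpha_i^\vee$ are linearly independent, and the $e$-th powers have finite index in $k^\times$ for every $e\geq1$. Hence the image of $a$ has finite index in $A$. Let $B$ be a set of coset representatives.

The elements $\alpha_i^\vee(\rho_i)$ with $i>l$ commute with $\varphi_1(c_n)\cdots\varphi_l(c_n)$, so they fix both $x$ and $x_n$. For $i\le l$, the element $\alpha_i^\vee(\lambda)$ fixes $x$. The element $\alpha_i^\vee(\lambda_n)$ fixes $x_n$, because $c_nd(\lambda_n)=\gamma_nc_n$. It follows that $xA$ and $x_nA$ are compact. Define
\[I_n=\left\{t\in k^\times:|\lambda_n|^{-1/2}\le|t|<|\lambda_n|^{1/2}\right\},\qquad Q_n=I_n^l\times\prod_{i>l}\{t\in k^\times:1\le|t|<|\rho_i|\}.\]
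Since $I_n$ is a fundamental domain for $\lambda_n^\Z$, every $f\in C_c(X)$ satisfies
\begin{equation}\label{eqn:average}
\mu_{x_n}(f)=\frac1{|B|}\sum_{b\in B}\frac1{\operatorname{vol}(Q_n)}\int_{Q_n}f(x_na(\mathbf t)b)\,d\mathbf t,
\end{equation}
where $d\mathbf t$ is the multiplicative Haar measure. Now,
\[x_na(\mathbf t)=xa(\mathbf t)\prod_{i\le l}\varphi_i\left(d(t_i)^{-1}c_nd(t_i)\right).\]
By Lemma \ref{lem:rankone}(2), the entries of $d(t)^{-1}c_nd(t)-1$ are at most a constant multiple of $\max\{|t|,|t|^{-1}\}^2/|\lambda_n|$. They therefore tend to zero uniformly on
\[I_n'=\left\{t\in I_n:\max\{|t|,|t|^{-1}\}\le|\lambda_n|^{1/2}/\log|\lambda_n|\right\},\]
and $\operatorname{vol}(I_n')/\operatorname{vol}(I_n)\to1$. As $f$ is bounded and uniformly continuous, replacing $x_n$ by $x$ on the right hand side of \eqref{eqn:average} changes it by $o(1)$.

The function $\mathbf t\mapsto f(xa(\mathbf t)b)$ is invariant under $t_i\mapsto\lambda t_i$ for $i\le l$. Apart from a set of bounded measure, $I_n$ is a disjoint union of fundamental domains for $\lambda^\Z$, whose number tends to infinity. Hence the right hand side of \eqref{eqn:average}, with $x$ in place of $x_n$, tends to $\mu_x(f)$.
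\end{proof}

\section{Arithmetic Lattices}\label{sec:arith}
Let $F$ be a totally real number field, with a place $v$ and an identification $F_v=k$. Let $\cO$ be the ring of elements of $F$ that are integral at every finite place other than $v$. The algebraic closure $\overline F$ is taken inside $\overline k$. An $F$-group $\bH$ is called \textbf{definite} if $\bH(F_w)$ is compact for every real place $w\ne v$. The group $\bH(\cO)$ is defined by a choice of matrix realization, and its commensurability class does not depend on that choice. More generally, an $F$-homomorphism $\bH\to\bH'$ maps a finite index subgroup of $\bH(\cO)$ into $\bH'(\cO)$.

Three results from the literature are required. The first is due to Borel and Harish-Chandra, and to Borel.

\begin{theorem}[{see \cite[Chapter I, \S3.2]{M91}}]\label{thm:BHC}
If $\bH$ is a definite semisimple $F$-group, then $\bH(\cO)$ is a lattice in $\bH(k)$. It is cocompact if $\bH$ is anisotropic over $F$, and in particular if $F$ has a real place other than $v$.
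\end{theorem}

The second is the arithmeticity theorem of Margulis.

\begin{theorem}[{\cite[Chapter IX]{M91}}]\label{thm:Margulis}
Let $\Gamma\subseteq G$ be a lattice. There exist a pair $(F,v)$ as above, a definite $F$-form $\bG$ of $\bG_0$, and a $k$-isomorphism $\bG\cong\bG_0$, under which $\Gamma$ is commensurable with $\bG(\cO)$.
\end{theorem}

The third is the Hasse principle of Kneser, Harder and Chernousov, applied to the simply connected groups that equal their own automorphism groups.

\begin{theorem}[{see \cite[Theorem 6.6]{PR}}]\label{thm:Hasse}
Let $\bG_0$ be of type $G_2$, $F_4$ or $E_8$. Two $F$-forms of $\bG_0$ that are isomorphic at every real place of $F$ are isomorphic over $F$.
\end{theorem}

\section{A Flexible Set in the Odd Orthogonal Groups}\label{sec:orth}
In this section, $\bG_0$ has type $B_m$ with $m\ge2$, and $\Gamma\subseteq G$ is any lattice. Fix $F$ and $\bG$ as in Theorem \ref{thm:Margulis}, and identify $\bG$ with $\bG_0$ over $k$. The short roots are $\pm\beta_1,\dots,\pm\beta_m$, where the $\beta_i$ are pairwise orthogonal, and the long roots are $\pm\beta_i\pm\beta_{i'}$ with $i\neq i'$.

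\begin{definition}
An element $g\in G$ is \textbf{decomposed} if the torus $g\bT_0g^{-1}$ of $\bG$ is defined over $F$, and every element of $\Gal(\overline F/F)$ sends each of its short roots to plus or minus itself.
\end{definition}

Let $g$ be decomposed. Then $\bH_i=g\varphi_{\beta_i}(\SL_2)g^{-1}$ is Galois stable, so it is a definite $F$-subgroup of $\bG$. By Theorem \ref{thm:BHC},
\[\Delta_i(g)=\{\delta\in\SL_2(k):\varphi_{\beta_i}(\delta)\in g^{-1}\Gamma g\}\]
is a lattice in $\SL_2(k)$. The groups $\bH_i$ do not commute with one another. Nevertheless, a perturbation inside one of them leads to a torus whose short root subgroups are all rational again.

\begin{lemma}\label{lem:decomposed}
Let $g$ be decomposed, and suppose that $\gamma=cd(\lambda)c^{-1}\in\Delta_i(g)$, where $c\in\SL_2(k)$ and $|\lambda|>1$. Then $g'=g\varphi_{\beta_i}(c)$ is decomposed. Moreover, $d(\lambda)\in\Delta_i(g')$, and $\Delta_{i'}(g')\cap D=\Delta_{i'}(g)\cap D$ for $i'\ne i$.
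\end{lemma}

\begin{proof}
Let $\mathbf S_0$ be the torus generated by the images of the $\beta_{i'}^\vee$ with $i'\ne i$. It is the identity component of $\ker\beta_i$, and it commutes with $\varphi_{\beta_i}(c)$. This and the definition of $c$ give the last sentence of the lemma.

The torus $\mathbf S=g\mathbf S_0g^{-1}=g'\mathbf S_0g'^{-1}$ is defined over $F$, because $g$ is decomposed. Let $\mathbf C$ be the image of $g'\beta_i^\vee g'^{-1}$. It is the centralizer in $\bH_i$ of any positive power of $g\varphi_{\beta_i}(\gamma)g^{-1}\in\Gamma$. One such power lies in $\bG(F)$, so $\mathbf C$ is defined over $F$. Hence so is $g'\bT_0g'^{-1}=\mathbf S\mathbf C$.

Consider the short roots of this torus. The $i$-th one is trivial on $\mathbf S$, and the Galois group acts on the characters of the one dimensional torus $\mathbf C$ by signs. For $i'\ne i$, the $i'$-th one is trivial on $\mathbf C$, and it agrees on $\mathbf S$ with the corresponding root of $g\bT_0g^{-1}$. In both cases, each Galois conjugate of the root is plus or minus the root.
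\end{proof}

\begin{theorem}\label{thm:flexB}
Let $\cP$ be the set of points $\Gamma g$ such that $g$ is decomposed and each $\Delta_i(g)$ contains an element $d(\lambda)$ with $|\lambda|>1$. Then $\cP$ is flexible.
\end{theorem}

\begin{proof}
It is first shown that $\cP$ is nonempty. The group $\bG$ is the spin group of a quadratic space $V$ over $F$, of dimension $2m+1$, which has Witt index $m$ over $k$. The hyperbolic planes form a nonempty open subset of the Grassmannian of planes in $V\otimes k$, and the $F$-rational planes are dense in this Grassmannian. So there is a plane $P_1\subseteq V$ that is hyperbolic over $k$. By Witt's theorem, $P_1^\perp$ has Witt index $m-1$ over $k$. Repeating the argument gives
\[V=P_1\perp\dots\perp P_m\perp V_0,\qquad \dim V_0=1,\]
with every $P_i$ hyperbolic over $k$. The preimage of $\prod_i\SO(P_i)$ in $\bG$ is a maximal $F$-torus that splits over $k$. Its short roots are the weights of the planes $P_i$, so the Galois group preserves each of them up to sign. As maximal split tori are conjugate under $G$, a decomposed element exists.

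Every lattice in $\SL_2(k)$ contains an element $cd(\lambda)c^{-1}$ with $c\in\SL_2(k)$ and $|\lambda|>1$. Applying Lemma \ref{lem:decomposed} for $i=1,\dots,m$ in turn therefore produces a point of $\cP$.

Take $\Psi=\{\beta_1,\dots,\beta_m\}$. In characteristic zero, the commutators of the root groups of $\pm\beta_i$ and $\pm\beta_{i'}$ fill out the root group of $\pm\beta_i\pm\beta_{i'}$. Hence the groups $G_{\beta_i}$ generate $G$.

Finally, let $x=\Gamma g\in\cP$, with $g$ as in the statement, and let $\beta_i\in\Psi$. Lemma \ref{lem:perturb} applies to the roots $\beta_1,\dots,\beta_m$, reordered so that $\beta_i$ comes first, with $l=1$ and $\Delta=\Delta_i(g)$. By Lemma \ref{lem:decomposed}, the resulting points $x_n=x\varphi_{\beta_i}(c_n)$ lie in $\cP$. This verifies Definition \ref{def:flexible}.
\end{proof}

\section{A Flexible Set in Types $D_{2m}$, $E_7$, $E_8$ and $G_2$}\label{sec:reciprocal}
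The previous section relies on a set of orthogonal roots whose root subgroups generate $G$. No such set exists in the remaining types. Instead, tori are used on which the Galois group acts by the scalars $\pm1$, so that \textit{every} root subgroup is rational. A perturbation in one root subgroup usually destroys this property. It is preserved when $r$ orthogonal directions are perturbed together, although the splitting field of the torus may change at each step.

\subsection{The Lattices $\Gamma_E$}\hfill\\
In this subsection the type of $\bG_0$ is arbitrary. Let $\theta$ be the Chevalley involution of $\bG_0$. It is defined over $\Z$, it inverts $\bT_0$, and it sends the vector $e_\alpha$ of a Chevalley basis to $-e_{-\alpha}$. The root embeddings given by this basis satisfy
\begin{equation}\label{eqn:theta}
\theta(\varphi_\alpha(h))=\varphi_\alpha(jhj^{-1}).
\end{equation}
Note that $jhj^{-1}=(h^\top)^{-1}$ for every $h\in\SL_2$.

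Fix $(F,v)$ as in Section \ref{sec:arith}. A quadratic extension $E$ of $F$ is \textbf{admissible} if $E\subseteq k$ and every real place $w\ne v$ of $F$ becomes complex in $E$. Such fields exist by weak approximation. Write $z\mapsto\bar z$ for the conjugation of $E/F$, write $\chi_E:\Gal(\overline F/F)\to\Z/2\Z$ for its character, and let $\cO_E$ be the integral closure of $\cO$ in $E$.

\begin{definition}
Let $E$ be admissible. The $F$-form $\bG_E$ of $\bG_0$ is obtained by letting $\tau\in\Gal(\overline F/F)$ act on $\bG_0(\overline F)$ by $g\mapsto\theta^{\chi_E(\tau)}(\tau g)$. The $F$-form $\bH_E$ of $\SL_2$ is defined in the same way, with conjugation by $j$ in place of $\theta$. Their groups of $\cO$-points are
\[\Gamma_E=\{g\in\bG_0(\cO_E):\bar g=\theta(g)\},\qquad\Delta_E=\{h\in\SL_2(\cO_E):\bar h=jhj^{-1}\}.\]
A point $x\in X$ is \textbf{reciprocal} if $\Lambda_x$ is commensurable with $\Gamma_E$ for some admissible $E$.
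\end{definition}

Since $E\subseteq k$, one has $\bG_E(k)=G$ and $\bH_E(k)=\SL_2(k)$. At a real place $w\ne v$, twisting by the Chevalley involution gives the compact real form. So $\Gamma_E$ and $\Delta_E$ are lattices, by Theorem \ref{thm:BHC}. By \eqref{eqn:theta}, each $\varphi_\alpha$ is an $F$-homomorphism from $\bH_E$ to $\bG_E$.

By Dirichlet's unit theorem, $\cO_E$ contains an element $\lambda$ of infinite order with $\lambda\bar\lambda=1$. It has absolute value one at all places not above $v$, so $|\lambda|\neq1$. Hence
\begin{equation}\label{eqn:unit}
\Delta_E\text{ contains an element }d(\lambda)\text{ with }|\lambda|>1.
\end{equation}

\subsection{Frames}\hfill\\
A \textbf{frame} is a list of $r$ pairwise orthogonal roots $\alpha_1,\dots,\alpha_r$ such that $\alpha_i\pm\alpha_{i'}$ is never a root. The images of the corresponding root embeddings commute.

\begin{lemma}\label{lem:frames}
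In types $D_{2m}$ $(m\geq2)$, $E_7$, $E_8$ and $G_2$, every root belongs to a frame.
\end{lemma}

\begin{proof}
In the simply laced types, the sum and difference of two orthogonal roots are too long to be roots. In the usual coordinates, a frame of $D_{2m}$ is given by $\varepsilon_{2i-1}\pm\varepsilon_{2i}$ for $1\le i\le m$. Frames of $E_7$ and $E_8$ come from their subsystems $D_6\times A_1$ and $D_8$. In $G_2$, a long root and a short root orthogonal to it form a frame. The lemma follows because the Weyl group is transitive on the roots of each length.
\end{proof}

The following lemma is a form of the classical Cayley transform along strongly orthogonal roots. Conjugation by $z$ is denoted by $\Ad(z)$.

\begin{lemma}\label{lem:signs}
Let $\alpha_1,\dots,\alpha_r$ be a frame. There are root embeddings $\varphi_i$ for $\alpha_i$, satisfying \eqref{eqn:theta}, such that the homomorphism
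\[\varphi:\SL_2\to\bG_0,\qquad\varphi(h)=\varphi_1(h)\cdots\varphi_r(h),\]
has $\Ad(\varphi(\pm j))=\theta$ and $\Ad(\varphi(\pm1))=\mathrm{id}$.
\end{lemma}

\begin{proof}
Begin with $\varphi_i=\varphi_{\alpha_i}$. The product map $\SL_2^r\to\bG_0$ has finite kernel, so $\mathbf C=\prod_i\varphi_i(\SO_2)$ is a torus of dimension $r$. It is therefore a maximal torus, and $\theta$ fixes it pointwise by \eqref{eqn:theta}. Over $\overline\Q$, an automorphism that fixes a maximal torus pointwise is conjugation by an element of that torus. Hence $\theta=\Ad(\prod_i\varphi_i(z_i))$ for some $z_i\in\SO_2(\overline\Q)$. Restricting to the image of $\varphi_i$ gives $\Ad(z_i)=\Ad(j)$, and so $z_i=\pm j$.

Conjugation by $\operatorname{diag}(1,-1)$ fixes each $d(t)$ and sends $j$ to $-j$. Whenever $z_i=-j$, compose $\varphi_i$ with it. The result is again a root embedding satisfying \eqref{eqn:theta}, and now $\Ad(\varphi(j))=\theta$. The remaining identities follow from $j^2=-1$ and $\theta^2=\mathrm{id}$.
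\end{proof}

\subsection{Changing the Quadratic Field}\hfill\\
The next lemma is the reason for using symmetric matrices in Lemma \ref{lem:rankone}.

\begin{lemma}\label{lem:field}
Let $E$ be admissible, and let $\varphi$ be as in Lemma \ref{lem:signs}. Suppose that $\gamma=cd(\lambda)c^{-1}\in\Delta_E$, where $c\in\SO_2(k)$, $\lambda\in k$ and $|\lambda|>1$. Then $E'=F(\lambda)$ is admissible, and $\varphi(c)^{-1}\Gamma_E\varphi(c)$ is commensurable with $\Gamma_{E'}$.
\end{lemma}

\begin{proof}
The trace $T=\lambda+\lambda^{-1}$ of $\gamma$ lies in $\cO$ and differs from $\pm2$. At a real place $w\ne v$, the group $\bH_E(F_w)$ is $\operatorname{SU}(2)$, so $T^2-4$ is negative at $w$. If no such place exists, then $F=\Q$, $k=\R$ and $T\in\Z$ with $|T|>2$, so that $T^2-4$ is not a rational square. In either case, $E'=F(\sqrt{T^2-4})\subseteq k$ is admissible.

The columns of $c$ are eigenvectors of $\gamma$ whose coordinates have squares summing to one. Hence $c\in\SO_2(\overline F)$. Fix $\tau\in\Gal(\overline F/F)$, and put
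\[\chi=\chi_E(\tau),\qquad\chi'=\chi_{E'}(\tau),\qquad\epsilon=c^{-1}\tau(c)\in\SO_2(\overline F).\]
As $c$ is orthogonal, $\gamma$ is symmetric, so $\bar\gamma=(\gamma^\top)^{-1}=\gamma^{-1}$. Thus $\tau(\gamma)=\gamma^{(-1)^\chi}$, whereas $\tau(\lambda)=\lambda^{(-1)^{\chi'}}$. Applying $\tau$ to the identity $\gamma=cd(\lambda)c^{-1}$ gives
\[d(\lambda)^{(-1)^\chi}=\epsilon\,d(\lambda)^{(-1)^{\chi'}}\epsilon^{-1}.\]
If $\chi=\chi'$, then $\epsilon$ is diagonal, and hence $\epsilon=\pm1$. Otherwise $\epsilon$ is antidiagonal, and hence $\epsilon=\pm j$. By Lemma \ref{lem:signs}, in both cases
\[\Ad(\varphi(\epsilon)^{-1})=\theta^{\chi+\chi'}.\]
For $g\in\bG_0(\overline F)$, write $\iota(g)=\varphi(c)^{-1}g\varphi(c)$. Since $\varphi$ is defined over $\Q$, the last identity yields
\[\tau(\iota(g))=\varphi(\epsilon)^{-1}\iota(\tau g)\varphi(\epsilon)=\theta^{\chi+\chi'}(\iota(\tau g)).\]
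By \eqref{eqn:theta}, $\theta$ fixes $\varphi(c)$, so it commutes with $\iota$. Therefore,
\[\theta^{\chi'}(\tau(\iota(g)))=\iota(\theta^\chi(\tau g)).\]
That is, $\iota$ intertwines the two twisted Galois actions. It is thus an $F$-isomorphism from $\bG_E$ to $\bG_{E'}$, and it maps $\Gamma_E$ to a group commensurable with $\Gamma_{E'}$.
\end{proof}

\begin{theorem}\label{thm:flexrec}
Let $\bG_0$ be of type $D_{2m}$ $(m\geq2)$, $E_7$, $E_8$ or $G_2$. If the set of reciprocal points of $X$ is nonempty, then it is flexible.
\end{theorem}

\begin{proof}
Let $\Psi$ be the set of all roots. Let $x$ be reciprocal, with $\Lambda_x$ commensurable with $\Gamma_E$. Let $\alpha$ be a root, and let $W$ be an open set meeting $xG_\alpha$. By Lemma \ref{lem:frames}, there is a frame with $\alpha_1=\alpha$. Choose $\varphi_1,\dots,\varphi_r$ and $\varphi$ as in Lemma \ref{lem:signs}.

Each $\varphi_i$ is an $F$-homomorphism from $\bH_E$ to $\bG_E$. Hence
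\[\Delta'=\{\delta\in\Delta_E:\varphi_i(\delta)\in\Lambda_x\text{ for all }i\}\]
has finite index in $\Delta_E$. The group $\Delta_E$ contains $j$, so it is stable under transposition. It follows that $\Delta=\Delta'\cap(\Delta')^\top$ has finite index in $\Delta_E$ and is stable under transposition. It contains a positive power of the element in \eqref{eqn:unit}.

Apply Lemma \ref{lem:perturb} with $l=r$, using the symmetric case of Lemma \ref{lem:rankone}. This shows that $xA$ is compact, and it gives points $x_n=x\varphi(c_n)$, with $c_n\in\SO_2(k)$, such that $\mu_{x_n}\to\mu_x$ and $x_nA$ meets $W$ for large $n$. The stabilizer of $x_n$ is $\varphi(c_n)^{-1}\Lambda_x\varphi(c_n)$. By Lemma \ref{lem:field}, it is commensurable with $\Gamma_{F(\lambda_n)}$. Hence $x_n$ is reciprocal.
\end{proof}

\section{Establishing the Main Results}\label{sec:proofs}
It remains to find one reciprocal point for an arbitrary lattice in the exceptional groups with trivial centre.

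\begin{lemma}\label{lem:exists}
Let $\bG_0$ be of type $G_2$, $F_4$ or $E_8$, and let $\Gamma\subseteq G$ be a lattice. For a suitable pair $(F,v)$, the space $X$ contains a reciprocal point.
\end{lemma}

\begin{proof}
Take $(F,v)$ and $\bG$ from Theorem \ref{thm:Margulis}, and let $E$ be admissible. Both $\bG$ and $\bG_E$ are split at $v$ and compact at every real place other than $v$. By Theorem \ref{thm:Hasse}, they are isomorphic over $F$. Hence some $k$-automorphism of $\bG_0$ maps $\Gamma$ to a group commensurable with $\Gamma_E$. As $\bG_0$ is its own automorphism group, this automorphism has the form $h\mapsto g^{-1}hg$ with $g\in G$. The point $\Gamma g$ is reciprocal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:every}]
In type $B_m$, the space $X$ contains a flexible set by Theorem \ref{thm:flexB}. In types $G_2$ and $E_8$, it contains one by Lemma \ref{lem:exists} and Theorem \ref{thm:flexrec}. Now apply Theorem \ref{thm:baire}.
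\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:some}]
If $\Gamma$ is commensurable with $\Gamma_E$, then the identity coset is reciprocal. So the first claim follows from Theorems \ref{thm:flexrec} and \ref{thm:baire}.

For the second claim, take $F$ to be a real quadratic field if $k=\R$. Otherwise, weak approximation and Krasner's lemma give a totally real field $F$ with a completion isomorphic to $k$. In both cases $F$ has a real place other than $v$, so every $\Gamma_E$ is cocompact by Theorem \ref{thm:BHC}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:F4}]
Write $L=\mathbf L(k)$, where $\mathbf L\supseteq\bT_0$ is the simply connected subgroup generated by the root groups of a subsystem of type $B_4$. It is stable under $\theta$, so it defines a definite $F$-subgroup of each $\bG_E$. Let $x$ be the reciprocal point given by Lemma \ref{lem:exists}. By Theorem \ref{thm:BHC}, $\Lambda_x\cap L$ is a lattice in $L$. Hence the natural map $(\Lambda_x\cap L)\backslash L\to X$ is proper \cite[Theorem 1.13]{Rag}, and so it is a homeomorphism onto the closed orbit $xL$. The corollary follows from Theorem \ref{thm:every}, applied to this lattice in $L$.
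\end{proof}

\end{document}
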